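\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Harnack's inequality for quotients of Jacobi fields\\ and a half-space theorem for entire minimal graphs in $\R^9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the quotient of two positive Jacobi fields on a smooth area-minimizing boundary in $\R^{n+1}$, $n\leqslant 8$, obeys Harnack's inequality with an absolute constant, although there is no curvature bound for $n=7,8$. As consequences, a complete boundary of this kind has only one positive Jacobi field up to a factor, and two disjoint entire minimal graphs over $\R^8$ are vertical translates of each other.

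\textbf{Keywords:} minimal surface equation, Jacobi fields, non-uniformly elliptic equations, Harnack inequality, half-space theorem.

\textbf{MSC (2020):} 35B53, 35J70, 35J93, 49Q05, 53A10.
\end{abstract}

\section{Introduction and main results}

The subject of this paper is the Jacobi equation
\begin{equation}\label{J}
\Delta\varphi+|A|^2\varphi=0\quad\text{on }\Sigma .
\end{equation}
Here $\Sigma$ is a hypersurface in an open set $U\subset\R^{n+1}$, $n\geqslant2$, with Laplace--Beltrami operator $\Delta$ and second fundamental form $A$. Smooth solutions of \eqref{J} are called Jacobi fields. We impose two conditions on $\Sigma$:
\begin{itemize}
\item[($\Sigma_1$)] $\Sigma=U\cap\partial E$ is smooth and properly embedded in $U$, and the open set $E$ lies locally on one side of it;
\item[($\Sigma_2$)] $E$ minimizes perimeter with respect to compactly supported variations in $U$.
\end{itemize}
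The smoothness in ($\Sigma_1$) is qualitative: no bound on $|A|$ is assumed.

Both conditions hold, with $U=\Omega\times\R$, for the graph of any solution of the minimal surface equation
\begin{equation}\label{MSE}
{\rm div}\bigg(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\bigg)=0,\quad x\in\Omega\subset\R^n,
\end{equation}
and $(1+|\nabla u|^2)^{-1/2}$ is a positive Jacobi field on the graph. They also hold, with $U=\R^{n+1}$, for the smooth hypersurfaces constructed on either side of a minimizing cone by Hardt and Simon \cite{HS} and, for cones with non-isolated singularities, by Wang \cite{W}.

Our starting point is the following Liouville problem for \eqref{MSE}: \emph{if $u>v$ are two entire solutions, must $u-v$ be constant?} This is the form that the strong half-space theorem of Hoffman and Meeks \cite{HM} takes for graphs. For $n\leqslant7$ the answer is yes, because all entire solutions are affine \cite{Sim,Gi}. For $n\geqslant 8$ there are non-affine entire solutions \cite{BDG,Si89}. The answer is then known when one of the two solutions is affine, by the gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM}. The classical estimates for the difference of two arbitrary solutions, due to Miklyukov \cite{Mi} and to Collin and Krust \cite{CK}, are two-dimensional. As far as we know, the problem has been open in every dimension $n\geqslant8$.

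The infinitesimal version of the problem asks whether a positive Jacobi field is unique up to a factor. The quotient $f=\psi/\varphi$ of two positive Jacobi fields solves
\begin{equation}\label{Q}
{\rm div}\big(\varphi^2\nabla f\big)=0\quad\text{on }\Sigma ,
\end{equation}
so one would like a Harnack inequality for \eqref{Q}. For $n\leqslant6$ it follows from the curvature estimates for minimizers. For $n\geqslant7$ the hypersurface may be arbitrarily close to a singular one, and \eqref{Q} is then far from uniformly elliptic. Bombieri and Giusti \cite{BG} extended Moser's theory \cite{Mo} to uniformly elliptic equations on minimizing boundaries, but their result controls $\varphi$ only in $L^p$ with $p<n/(n-2)$. This does not even bound the integral of the weight $\varphi^2$. Moreover, the desired inequality is false on singular limits: both $|X|^{-2}$ and $|X|^{-3}$ are Jacobi fields on the regular part of the Simons cone in $\R^8$.

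Several related results are known. Farina \cite{Fa} proved that an entire solution of \eqref{MSE} is affine if $n-7$ of its partial derivatives are bounded on one side. Simon \cite{Si21} and Edelen and Sz\'ekelyhidi \cite{ES} proved Liouville theorems for hypersurfaces lying on one side of a cylindrical cone, under strict stability and strict minimality assumptions on the cone. Lohkamp \cite{Lo} obtained boundary Harnack inequalities along the singular set of a minimizer for operators satisfying a Hardy-type coercivity condition, which stability alone does not provide.

In this paper we prove the Harnack inequality for \eqref{Q} when $n\leqslant8$, with no assumption on tangent cones. This answers both questions for $n=8$, the first dimension with non-affine entire solutions. We do not settle them for $n\geqslant9$.

We write $B_\rho(X)$ for open balls in $\R^{n+1}$, $\mu$ for the $n$-dimensional Hausdorff measure on $\Sigma$, and $\fint$ for the mean value with respect to $\mu$. We set
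$$
\Sigma_\rho(X):=\Sigma\cap B_\rho(X),\qquad m_h(X,\rho):=\inf_{\Sigma_\rho(X)}h .
$$

\begin{definition}
{\rm The regularity scale (cf. \cite{CN}) of $\Sigma$ at $X\in\Sigma$ is
$$
r(X):=\sup\big\{s>0:\ B_s(X)\subset U\ \text{ and }\ |A|\leqslant 1/s\ \text{ on }\Sigma_s(X)\big\}.
$$}
\end{definition}

The function $r$ is positive, and $|r(X)-r(Y)|\leqslant|X-Y|$ (unless $\Sigma$ is a hyperplane in $U=\R^{n+1}$, when $r\equiv\infty$). The letters $C$ and $c$ denote positive absolute constants that may change at each occurrence.

The first result refines the weak Harnack inequality of \cite{BG} by a weight that is large where $\Sigma$ is almost singular.

\begin{theorem}[weighted weak Harnack inequality]\label{T1}
Let $n=8$, let $\Sigma$ satisfy $(\Sigma_1)$, $(\Sigma_2)$, and let $\varphi$ be a positive Jacobi field on $\Sigma$. There are absolute constants $L$ and $C$ such that, whenever $X\in\Sigma$ and $B_{L\rho}(X)\subset U$,
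\begin{equation}\label{WH}
\fint_{\Sigma_\rho(X)}\varphi\,\Big(1+\frac{\rho}{r}\Big)^{71/20}d\mu\leqslant C\,m_\varphi(X,\rho).
\end{equation}
\end{theorem}

Our principal result is the next one.

\begin{theorem}[Harnack inequality for quotients]\label{T2}
There are absolute constants $\beta\in(0,1)$ and $C$ with the following property. Let $n\leqslant8$, let $\Sigma$ satisfy $(\Sigma_1)$, $(\Sigma_2)$ in $U=B_R(X_0)$, and let $\varphi$, $\psi$ be positive Jacobi fields on $\Sigma$. Then
\begin{equation}\label{H}
\frac{\psi(X)}{\varphi(X)}\leqslant C\,\frac{\psi(X')}{\varphi(X')}\qquad\text{for all }X,X'\in\Sigma_{\beta R}(X_0).
\end{equation}
\end{theorem}

\begin{corollary}\label{C1}
Let $\Sigma$ and $\varphi$ be as in Theorem \ref{T2}, and let $\psi$ be a Jacobi field of arbitrary sign. Then, with an absolute constant $\alpha>0$,
$$
\osc_{\Sigma_\rho(X_0)}\frac{\psi}{\varphi}\leqslant C\Big(\frac{\rho}{R}\Big)^{\alpha}\osc_{\Sigma_R(X_0)}\frac{\psi}{\varphi},\qquad 0<\rho\leqslant R .
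$$
If $(\Sigma_1)$, $(\Sigma_2)$ hold with $U=\R^{n+1}$, $n\leqslant8$, then any two positive Jacobi fields on $\Sigma$ are proportional.
\end{corollary}

Since the constants in \eqref{H} do not depend on $\Sigma$, the inequality can be integrated along a family of minimal graphs.

\begin{theorem}[Harnack inequality for differences]\label{T3}
Let $n\leqslant8$, and let $u>v$ solve \eqref{MSE} in $\{|x|<R\}$. Then, with $\beta$ and $C$ from Theorem \ref{T2},
$$
u(x)-v(x)\leqslant C\big(u(y)-v(y)\big)
$$
for all $x$, $y$ in the set $S:=\big\{x:\ \max\{|x|,|u(x)|,|v(x)|\}<\beta R/4\big\}$.
\end{theorem}

No bound on $u$ or $v$ is required away from the two points $x$ and $y$.

\begin{corollary}[half-space theorem]\label{C2}
Let $u$ and $v$ be entire solutions of \eqref{MSE} in $\R^8$. If $u-v$ is bounded from above or from below, then it is constant. In particular, two disjoint entire minimal graphs over $\R^8$ are vertical translates of each other.
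\end{corollary}

Two of our tools have close predecessors. Lemma \ref{Lgrowth} is a variant, for a slightly weakened potential, of the growth estimates for positive Jacobi fields of Simon \cite{Si08}, Wang \cite{W}, and Chodosh, Mantoulidis and Schulze \cite{CMS}. The idea of adapting a radial cut-off function to a non-uniformly elliptic weight, used in Lemma \ref{Lcut}, is due to Bella and Sch\"affner \cite{BS}.

The restriction on $n$ comes from comparing two exponents. Estimates such as Lemma \ref{Lgrowth} are available for exponents below $\frac{n-2}{2}-\big(\frac{(n-2)^2}{4}-(n-1)\big)^{1/2}$, while the argument of Section 3 needs an exponent above $\frac{n-5}{2}$. For $n=8$ these numbers are $3-\sqrt2$ and $3/2$. For $n\geqslant9$ they are in the wrong order.

Sections 2, 3 and 4 are devoted to Theorems \ref{T1}, \ref{T2} and \ref{T3}, respectively.

\section{Proof of Theorem \ref{T1} (the weighted weak Harnack inequality)}

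In this section and the next one $n=8$, $\Sigma$ satisfies $(\Sigma_1)$, $(\Sigma_2)$, and $\varphi$ is a positive Jacobi field. We write $m:=m_\varphi$ and fix
$$
\kappa:=\frac{31}{20},\qquad\text{so that}\qquad \kappa(6-\kappa)<7,\quad 2+\kappa=\frac{71}{20}>\frac72,\quad 2+2\kappa=\frac{51}{10}.
$$
A ball $B_\rho(X)$ is called \emph{interior} if $X\in\Sigma$ and $B_{L\rho}(X)\subset U$, where $L$ is a large absolute constant. A proof may apply earlier statements to balls that are larger by a fixed factor, so $L$ is allowed to increase from one statement to the next.

We use four known facts.

\begin{itemize}
\item[(K1)] (See \cite{Gi}.) If $X\in\Sigma$ and $B_\rho(X)\subset U$, then $\Theta(X,\rho):=\rho^{-8}\mu(\Sigma_\rho(X))$ is non-decreasing in $\rho$ and $c\leqslant\Theta(X,\rho)\leqslant C$. Every sequence of perimeter minimizers in a ball has a subsequence that converges, together with the perimeter measures, to a minimizer. The singular set of the limit boundary is closed and has dimension at most one. Near regular points the convergence is smooth and of multiplicity one. If $\Theta(0,\cdot)$ is constant for the limit, then the limit is a cone.

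\item[(K2)] (Bombieri and Giusti \cite{BG}.) There is an absolute constant $L_0\geqslant2$, which we take to be a power of $2$, with the following property. If $X\in\Sigma$ and $B_{L_0\rho}(X)\subset U$, then
\begin{equation}\label{P}
\fint_{\Sigma_\rho(X)}\Big|g-\fint_{\Sigma_\rho(X)}g\,d\mu\Big|\,d\mu\leqslant C\rho\fint_{\Sigma_{L_0\rho}(X)}|\nabla g|\,d\mu
\end{equation}
for every locally Lipschitz $g$, and
\begin{equation}\label{BG}
\fint_{\Sigma_\rho(X)}h\,d\mu\leqslant C\,m_h(X,\rho)
\end{equation}
for every positive superharmonic function $h$ on $\Sigma_{L_0\rho}(X)$.

\item[(K3)] (Mean value inequality, see \cite[Chapter 1]{CM}.) If $X\in\Sigma$, $B_s(X)\subset U$, and a locally Lipschitz function $w\geqslant0$ satisfies $\Delta w\geqslant -s^{-2}w$ weakly on $\Sigma_s(X)$, then $w(X)\leqslant C\fint_{\Sigma_s(X)}w\,d\mu$.

\item[(K4)] (Simons \cite{Sim} for smooth links, Zhu \cite{Z} in general.) Let $M$ be the regular part of the link of a minimizing cone in $\R^9$ other than a hyperplane. Then
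$$
\sup\Big\{\int_M\big(|A_M|^2\vartheta^2-|\nabla\vartheta|^2\big):\ \vartheta\in C_0^\infty(M),\ \int_M\vartheta^2=1\Big\}\geqslant7 .
$$
\end{itemize}

Positive Jacobi fields are superharmonic, so \eqref{BG} applies to them. Together with (K1) it gives $m(X,\rho)\leqslant C\,m(X,2\rho)$ for interior balls. Hence, for an interior ball $B_\rho(X)$ and $Y\in\Sigma$,
\begin{equation}\label{comp}
c\,m(X,\rho)\leqslant m(Y,s)\leqslant C\,m(X,\rho)\qquad\text{if }|X-Y|\leqslant20\rho,\quad \rho/20\leqslant s\leqslant20\rho,
\end{equation}
because each of the two balls lies in a fixed multiple of the other. Next, (K3) with $s=\min\{\rho,r(X)\}$, followed by (K1) and \eqref{BG}, gives
\begin{equation}\label{point}
\varphi(X)\leqslant C\Big(1+\frac{\rho}{r(X)}\Big)^{8}m(X,\rho).
\end{equation}

\begin{lemma}\label{Lcurv}
If $B_{r(X)}(X)$ is interior, then $\int_{\Sigma_{4r(X)}(X)}|A|^2\,d\mu\geqslant c\,r(X)^6$.
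\end{lemma}

\begin{proof}
Otherwise, after scaling, there are hypersurfaces $\Sigma^i\ni0$ with $r(0)=1$ and $\int_{\Sigma^i\cap B_4(0)}|A|^2\,d\mu\to0$. A subsequence converges in $B_4(0)$ to a minimizing boundary whose regular part is totally geodesic. Each component of the regular part lies in a hyperplane $\Pi$. It is open and closed in the complement of the singular set in $\Pi\cap B_4(0)$, and this complement is connected by (K1). So the limit is a finite union of sets $\Pi\cap B_4(0)$, locally in $B_4(0)$. Two of them cannot meet, since this would create a singular set of dimension seven. Thus the limit is smooth and flat, and $|A|\to0$ uniformly on $\Sigma^i\cap B_3(0)$. Then $r(0)\geqslant2$ for large $i$, a contradiction.
\end{proof}

\begin{lemma}[growth of supersolutions]\label{Lgrowth}
There is an absolute constant $\varepsilon\in(0,1/2)$ with the following property. Let $X\in\Sigma$, $B_\rho(X)\subset U$ and $r(X)\leqslant\rho$. If $h$ is smooth and positive on $\Sigma_\rho(X)$ and
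\begin{equation}\label{super}
\Delta h+(1-\varepsilon)|A|^2h\leqslant0,
\end{equation}
then $h(X)\geqslant c\,\big(\rho/r(X)\big)^{\kappa}\,m_h(X,\rho)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that the following holds for some $\varepsilon$. If $B_s(X)\subset U$, if $h>0$ satisfies \eqref{super} on $\Sigma_s(X)$, and if
\begin{equation}\label{conical}
r(X)\leqslant\varepsilon s,\qquad \Theta(X,s)-\Theta(X,\varepsilon s)\leqslant\varepsilon,
\end{equation}
then
\begin{equation}\label{step}
m_h(X,as)\geqslant a^{-\kappa}m_h(X,s)\quad\text{for some }a\in[\varepsilon,1/2].
\end{equation}

Suppose that this fails for $\varepsilon=1/i$, $i\geqslant3$, with hypersurfaces $\Sigma^i$ and functions $h_i$. We normalize $X=0$, $s=1$ and $m_{h_i}(0,1)=1$. By \eqref{conical} and (K1), a subsequence of $\Sigma^i$ converges in $B_1(0)$ to a minimizing cone $\mathbf C$. It is not a hyperplane, since $r(0)\to0$. The failure of \eqref{step}, together with \eqref{BG}, gives
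\begin{equation}\label{mass}
\int_{\Sigma^i\cap B_a(0)}h_i\,d\mu\leqslant C a^{8-\kappa},\qquad 1/i\leqslant a\leqslant1/L_0 .
\end{equation}

The functions $H_i:=\ln h_i$ are non-negative and satisfy
$$
-\Delta H_i\geqslant|\nabla H_i|^2+(1-1/i)|A|^2 .
$$
Hence $\int\zeta^2|\nabla H_i|^2\,d\mu\leqslant4\int|\nabla\zeta|^2\,d\mu$ for every test function $\zeta$. We regard the $H_i$ as functions on compact subsets of the regular part of $\mathbf C\cap B_{1/L_0}(0)$. By the last estimate and \eqref{mass}, a subsequence converges weakly in $W^{1,2}_{\rm loc}$ and almost everywhere to a function $H\geqslant0$. By lower semicontinuity, $-\Delta H\geqslant|\nabla H|^2+|A|^2$ in the weak sense. By Fatou's lemma, \eqref{mass} holds for $e^H$ on $\mathbf C$ for all $a\leqslant1/L_0$.

Write the regular points of $\mathbf C$ as $e^\tau\omega$ with $\omega\in M$. The inequality for $H$ becomes
$$
H_{\tau\tau}+6H_\tau+H_\tau^2+\Delta_MH+|\nabla_MH|^2+|A_M|^2\leqslant0 .
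$$
By (K4) there is $\vartheta\in C_0^\infty(M)$ with $\int_M\vartheta^2=1$ and
$$
\delta:=\int_M\big(|A_M|^2\vartheta^2-|\nabla\vartheta|^2\big)-\kappa(6-\kappa)>0 .
$$
Multiply the inequality by $\vartheta^2$, integrate over $M$, and use
$$
H_\tau^2\geqslant-2\kappa H_\tau-\kappa^2,\qquad \vartheta^2|\nabla_MH|^2-2\vartheta\,\nabla\vartheta\cdot\nabla_MH\geqslant-|\nabla\vartheta|^2 .
$$
For $W(\tau):=\kappa\tau+\int_M H(e^\tau\omega)\,\vartheta^2\,d\omega$ and $k:=6-2\kappa>0$ we obtain
$$
W''+kW'\leqslant-\delta\quad\text{in the sense of distributions on }(-\infty,-\ln L_0).
$$
Thus $e^{k\tau}(W'+\delta/k)$ is non-increasing. If it were positive somewhere, $W$ would tend to $-\infty$ exponentially fast as $\tau\to-\infty$. This is impossible, because $W(\tau)\geqslant\kappa\tau$. Therefore $W'\leqslant-\delta/k$, and $W(\tau)\to+\infty$ as $\tau\to-\infty$.

On the other hand, \eqref{mass} gives $\int_{\tau-1}^{\tau}\int_Me^H\,d\omega\,d\tau'\leqslant Ce^{-\kappa\tau}$. By Jensen's inequality, $\int_{\tau-1}^\tau W\,d\tau'\leqslant C+\ln\max\vartheta^2$. This contradiction proves the claim.

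\emph{Step 2.} Put $s_0:=\rho$. As long as $\varepsilon s_j\geqslant r(X)$, define $s_{j+1}$ as follows. If the second condition in \eqref{conical} holds for $s=s_j$, let $s_{j+1}:=as_j$ with $a$ from \eqref{step}. Otherwise let $s_{j+1}:=\varepsilon s_j$, and note that $m_h(X,s_{j+1})\geqslant m_h(X,s_j)$. By (K1) the second case occurs at most $C/\varepsilon$ times. The process stops at some $s_J<r(X)/\varepsilon$, and
$$
h(X)\geqslant m_h(X,s_J)\geqslant\varepsilon^{C\kappa/\varepsilon}\,(\rho/s_J)^{\kappa}\,m_h(X,\rho).
$$
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The idea is to pair $\varphi$ with a solution of the weakened equation. We may assume that $\rho=1$. Choose $K\in(11,12)$ such that $\partial B_K(X)$ is transversal to $\Sigma$, and put $D:=\Sigma_K(X)$. Every component of $D$ has non-empty boundary, and $\varphi$ is a positive solution of \eqref{super} on $\overline D$. So the maximum principle holds for the operator in \eqref{super}, and the problem
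$$
\Delta h+(1-\varepsilon)|A|^2h=-1\ \text{ in }D,\qquad h=0\ \text{ on }\partial D,
$$
has a positive solution. Since $\Delta h\leqslant-1$ and $\Delta|Y-X|^2=16$, we have $h(Y)\geqslant(K^2-|Y-X|^2)/16$. In particular $h\geqslant1$ on $\Sigma_{10}(X)$. Lemma \ref{Lgrowth}, applied in $B_5(Z)$, now gives
\begin{equation}\label{hlow}
h(Z)\geqslant c\,r(Z)^{-\kappa}\qquad\text{for }Z\in\Sigma_5(X)\text{ with }r(Z)\leqslant5 .
\end{equation}
By Green's formula, with $\nu$ the outer conormal,
$$
\varepsilon\int_D|A|^2h\varphi\,d\mu-\int_D\varphi\,d\mu=\int_D(\varphi\Delta h-h\Delta\varphi)\,d\mu=\int_{\partial D}\varphi\,\partial_\nu h\leqslant0 .
$$
Using \eqref{BG} and \eqref{comp}, we conclude that
\begin{equation}\label{dual}
\int_D|A|^2h\varphi\,d\mu\leqslant C\,m(X,1).
\end{equation}

Let $Y\in\Sigma_1(X)$ and $r(Y)\leqslant1$. By \eqref{point}, $\varphi(Y)\leqslant C\,m(Y,4r(Y))$. So Lemma \ref{Lcurv} yields
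$$
\varphi(Y)\,r(Y)^{-2-\kappa}\leqslant C\,r(Y)^{-8-\kappa}\int_{\Sigma_{4r(Y)}(Y)}|A|^2\varphi\,d\mu .
$$
Every point $Z\in\Sigma_{4r(Y)}(Y)$ lies in $\Sigma_5(X)$ and satisfies $\max\{|Y-Z|,r(Z)\}\leqslant5r(Y)\leqslant5$. Moreover, by (K1),
$$
\int_{\Sigma_4(Z)}\max\{|Y-Z|,r(Z)\}^{-8-\kappa}\,d\mu(Y)\leqslant C\,r(Z)^{-\kappa}.
$$
Fubini's theorem, \eqref{hlow} and \eqref{dual} therefore give
$$
\int_{\Sigma_1(X)\cap\{r\leqslant1\}}\varphi\,r^{-2-\kappa}\,d\mu\leqslant C\int_{\Sigma_5(X)\cap\{r\leqslant5\}}|A|^2\varphi\,r^{-\kappa}\,d\mu\leqslant C\,m(X,1).
$$
On the set $\{r>1\}$ the weight in \eqref{WH} is bounded, and \eqref{BG} applies. This proves \eqref{WH}.
\end{proof}

We record a consequence. Much stronger estimates of this type are known \cite{CN}, but the following one suffices.

\begin{lemma}\label{Lvol}
For every interior ball $B_\rho(X)$ and every $\lambda>0$,
\begin{equation}\label{vol}
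\mu\big(\Sigma_\rho(X)\cap\{r\leqslant\lambda\rho\}\big)\leqslant C\lambda^{51/10}\rho^8 .
\end{equation}
\end{lemma}

\begin{proof}
By (K1) we may assume that $\lambda\leqslant1$. Lemma \ref{Lgrowth} with $h=\varphi$ and \eqref{comp} show that $\varphi\geqslant c\lambda^{-\kappa}m(X,\rho)$ on the set in question. Now insert this bound into \eqref{WH}.
\end{proof}

\section{Proof of Theorem \ref{T2} (the Harnack inequality for quotients)}

It suffices to treat $n=8$. For smaller $n$ we replace $\Sigma$ by $\Sigma\times\R^{8-n}$ and extend the Jacobi fields as constants in the new variables. We set
$$
\sigma:=\frac{39}{20}<2,\qquad \mathcal D:=\{2^{-j}:\ j=0,1,2,\ldots\}.
$$
We have no bound for $\varphi$ in $L^2$. The next lemma provides one on a large set of spheres, simultaneously at all scales.

\begin{lemma}[choice of a cut-off function]\label{Lcut}
Let $B_1(0)$ be an interior ball. There are a Borel set $\Gamma\subset\Sigma_2(0)$ and a Lipschitz function $\eta:\Sigma\to[0,1]$ such that $\eta=1$ on $\Sigma_1(0)$, $\eta=0$ outside $\Sigma_2(0)$, $|\nabla\eta|\leqslant2\chi_\Gamma$ almost everywhere, and
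\begin{equation}\label{L2}
\int_{\Gamma\cap B_s(Z)}\varphi^2\,d\mu\leqslant C\,s^{8-\sigma}m(Z,s)^2\qquad\text{for all }Z\in\Sigma_3(0),\ s\in\mathcal D .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large absolute constant. We call $Y\in\Sigma_2(0)$ \emph{bad} if
\begin{equation}\label{bad}
\varphi(Y)>\Lambda\,s^{-\sigma}\Big(1+\frac{s}{r(Y)}\Big)^{7/2}m(Y,s)\quad\text{for some }s\in\mathcal D .
\end{equation}
For large $\Lambda$, \eqref{point} shows that \eqref{bad} can hold only with $s>r(Y)$. On $\Sigma_3(0)$ we define
$$
F:=\sum_{s\in\mathcal D}F_s,\qquad F_s:=s^{\sigma-7}\Big(\frac sr\Big)^{7/2}\frac{\varphi}{m(\cdot\,,2s)}\,\chi_{\{r\leqslant2s\}} .
$$

We first estimate the integral of $F$. Take a maximal $s$-separated set $\{X_i\}$ in $\Sigma_3(0)\cap\{r\leqslant2s\}$. The sets $\Sigma_{s/2}(X_i)$ are disjoint and lie in $\Sigma_4(0)\cap\{r\leqslant3s\}$. By \eqref{vol} and (K1), there are at most $Cs^{51/10-8}$ points $X_i$. The balls $B_s(X_i)$ cover the set where $F_s\neq0$. By \eqref{comp} and \eqref{WH}, the integral of $F_s$ over each of them is at most $Cs^{\sigma+1}$. Hence
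\begin{equation}\label{F}
\int_{\Sigma_3(0)}F\,d\mu\leqslant C\sum_{s\in\mathcal D}s^{\sigma-7+51/10}=C\sum_{s\in\mathcal D}s^{1/20}\leqslant C .
\end{equation}

Now let $Y$ be bad, let $s$ be as in \eqref{bad}, and let $Y'\in\Sigma_{r(Y)/2}(Y)$. Then
$$
\tfrac12r(Y)\leqslant r(Y')\leqslant\tfrac32r(Y)\leqslant2s,\qquad \varphi(Y')\geqslant m(Y,r(Y))\geqslant c\,\varphi(Y),\qquad m(Y',2s)\leqslant m(Y,s),
$$
where we used \eqref{point}. Consequently $F_s(Y')\geqslant c\Lambda\,r(Y)^{-7}$, and so
$$
r(Y)\leqslant\frac{C}{\Lambda}\int_{\Sigma_{r(Y)/2}(Y)}F\,d\mu .
$$
By Vitali's covering lemma and \eqref{F}, the bad points can be covered by countably many balls whose diameters add up to at most $C/\Lambda$. We fix $\Lambda$ so that this sum is at most $1/2$. Then there is a Borel set $G\subset(1,2)$ of length $|G|\geqslant1/2$ such that
$$
\Gamma:=\{Y\in\Sigma:\ |Y|\in G\}
$$
contains no bad point. The function $\eta(Y):=|G\cap(|Y|,\infty)|/|G|$ has the stated properties.

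Finally, for $Y\in\Gamma\cap B_s(Z)$ the inequality opposite to \eqref{bad} and \eqref{comp} give
$$
\varphi(Y)^2\leqslant C\,s^{-\sigma}m(Z,s)\,\varphi(Y)\Big(1+\frac{s}{r(Y)}\Big)^{7/2}.
$$
Integrating and applying \eqref{WH} in $B_s(Z)$, we obtain \eqref{L2}.
\end{proof}

Let $f:=\psi/\varphi$. For $X\in\Sigma$ and $t>0$ we introduce
$$
g_t:=(t-f)_+,\qquad \mathcal E_t(\rho):=\int_{\Sigma_\rho(X)}\varphi^2|\nabla g_t|^2\,d\mu,\qquad P(\rho):=\rho^6m(X,\rho)^2 .
$$
Note that $0\leqslant g_t\leqslant t$, that $\mathcal E_t(\rho)$ is non-decreasing in $t$, and that
\begin{equation}\label{Pd}
P(3\rho)\leqslant3^6P(\rho).
\end{equation}
The next lemma says that the energy decays rapidly if the set $\{f<t\}$ is confined to a thin neighbourhood of the almost singular points.

\begin{lemma}[energy decay]\label{Ldecay}
Let $B_\rho(X)$ be an interior ball. Then
\begin{equation}\label{cap}
\mathcal E_t(\rho)\leqslant C\,t^2P(\rho).
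\end{equation}
Moreover, for every $\theta>0$ there are $\lambda=\lambda(\theta)\in(0,1)$ and $K=K(\theta)$ such that the condition
\begin{equation}\label{conf}
g_t=0\quad\text{on }\Sigma_{3\rho}(X)\cap\{r\geqslant\lambda\rho\}
\end{equation}
implies
\begin{gather}
\mathcal E_t(\rho)\leqslant\theta\,\mathcal E_t(3\rho),\label{dec}\\
g_t\leqslant K\Big(\frac{\mathcal E_t(3\rho)}{P(3\rho)}\Big)^{1/2}\quad\text{on }\Sigma_{\rho}(X)\cap\{r\geqslant\lambda\rho/3\}.\label{sup}
\end{gather}
\end{lemma}

\begin{proof}
We normalize $X=0$ and $\rho=1$, and drop the index $t$. Testing \eqref{Q} with $g\eta^2$, where $\eta$ comes from Lemma \ref{Lcut}, we get
\begin{equation}\label{Cacc}
\mathcal E(1)\leqslant4\int_\Sigma\varphi^2g^2|\nabla\eta|^2\,d\mu\leqslant16\int_\Gamma\varphi^2g^2\,d\mu .
\end{equation}
Cover $\Sigma_2(0)$ by boundedly many unit balls centred on it. Then \eqref{cap} follows from $g\leqslant t$, \eqref{L2} and \eqref{comp}.

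Let $d\in\mathcal D$, $d\leqslant1/L_0$, be a number to be fixed below. By \eqref{vol} and (K1), we can choose $\lambda\leqslant d$, depending only on $d$, so that \eqref{conf} forces $g$ to vanish on at least half of $\Sigma_d(Y)$ for every $Y\in\Sigma_2(0)$. Then \eqref{P} gives
\begin{equation}\label{avg}
\fint_{\Sigma_d(Y)}g\,d\mu\leqslant Cd\fint_{\Sigma_{L_0d}(Y)}|\nabla g|\,d\mu .
\end{equation}
We estimate the differences of the mean values of $g$ over $\Sigma_d(Y),\Sigma_{d/2}(Y),\ldots$ by \eqref{P} as well. With $e:=\varphi^2|\nabla g|^2$, and with sums over $s\in\mathcal D$, $s\leqslant L_0d$, this leads to
$$
g(Y)\leqslant C\sum_s s\fint_{\Sigma_s(Y)}|\nabla g|\,d\mu\leqslant C\sum_s\frac{s}{m(Y,s)}\Big(s^{-8}\int_{\Sigma_s(Y)}e\,d\mu\Big)^{1/2}.
$$
By Fubini's theorem, \eqref{comp} and \eqref{L2},
\begin{align*}
\int_\Gamma\frac{\varphi(Y)^2}{m(Y,s)^2}\int_{\Sigma_s(Y)}e(Z)\,d\mu(Z)\,d\mu(Y)
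&\leqslant C\int_{\Sigma_3(0)}\frac{e(Z)}{m(Z,s)^2}\int_{\Gamma\cap B_s(Z)}\varphi(Y)^2\,d\mu(Y)\,d\mu(Z)\\
&\leqslant C\,s^{8-\sigma}\mathcal E(3).
\end{align*}
Minkowski's inequality therefore yields
$$
\Big(\int_\Gamma\varphi^2g^2\,d\mu\Big)^{1/2}\leqslant C\sum_s s^{1-\sigma/2}\,\mathcal E(3)^{1/2}\leqslant C\,d^{1/40}\mathcal E(3)^{1/2}.
$$
In view of \eqref{Cacc}, we obtain \eqref{dec} by fixing $d=d(\theta)$ small enough.

To prove \eqref{sup}, let $Y\in\Sigma_1(0)$ with $r(Y)\geqslant\lambda/3$, and put $s:=\lambda/6$. We write $C_\theta$ for constants depending only on $\theta$. On $\Sigma_s(Y)$ we have $|A|\leqslant1/s$ and $r\geqslant s$. By \eqref{point} and \eqref{comp}, it follows that $m(0,3)\leqslant\varphi\leqslant C_\theta\,m(0,3)$ there. The function $w:=\varphi g=(t\varphi-\psi)_+$ is the positive part of a Jacobi field, so $\Delta w\geqslant-|A|^2w$ weakly. Now (K3), \eqref{avg} and H\"older's inequality give
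$$
g(Y)\leqslant C_\theta\fint_{\Sigma_s(Y)}g\,d\mu\leqslant C_\theta\fint_{\Sigma_d(Y)}g\,d\mu\leqslant C_\theta\int_{\Sigma_3(0)}|\nabla g|\,d\mu\leqslant C_\theta\,\frac{\mathcal E(3)^{1/2}}{m(0,3)} .
$$
This is \eqref{sup}.
\end{proof}

The last step is an iteration in the manner of De Giorgi, in which the radius and the level decrease together.

\begin{lemma}\label{Lpoint}
For every interior ball $B_\rho(X)$ we have $f(X)\geqslant c\,m_\psi(X,\rho)/m_\varphi(X,\rho)$.
\end{lemma}

\begin{proof}
Fix $\theta:=3^{-6}/4$, and let $\lambda$ and $K$ be the corresponding constants from Lemma \ref{Ldecay}. Let $\theta'>0$ be a small absolute constant, and put $\lambda':=\min\{\lambda,\lambda(\theta')\}$. By \eqref{point}, and by \eqref{comp} applied to both $\varphi$ and $\psi$, there is $c'>0$ depending only on $\lambda'$ such that
$$
f\geqslant t_0:=c'\,\frac{m_\psi(X,\rho)}{m_\varphi(X,\rho)}\quad\text{on }\Sigma_{9\rho}(X)\cap\{r\geqslant\lambda'\rho\}.
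$$
Apply \eqref{dec} with $\theta'$ and radius $3\rho$, and then \eqref{cap} and \eqref{Pd}:
$$
\mathcal E_{t_0}(3\rho)\leqslant\theta'\mathcal E_{t_0}(9\rho)\leqslant C\theta'\,t_0^2\,P(3\rho).
$$
We fix $\theta'$ so that $C\theta'\leqslant(4K)^{-2}$.

For $k=0,1,2,\ldots$ define
$$
\rho_k:=3^{-k}\rho,\qquad t_k:=\frac{t_0}{2}\,(1+2^{-k}),\qquad y_k:=\frac{\mathcal E_{t_k}(3\rho_k)}{P(3\rho_k)} .
$$
We show by induction that
\begin{equation}\label{ind}
g_{t_k}=0\ \text{ on }\Sigma_{3\rho_k}(X)\cap\{r\geqslant\lambda\rho_k\},\qquad y_k\leqslant4^{-k}\Big(\frac{t_0}{4K}\Big)^2 .
\end{equation}
The case $k=0$ has just been proved. If \eqref{ind} holds for some $k$, then \eqref{sup} gives
$$
g_{t_k}\leqslant Ky_k^{1/2}\leqslant2^{-k-2}t_0=t_k-t_{k+1}\quad\text{on }\Sigma_{3\rho_{k+1}}(X)\cap\{r\geqslant\lambda\rho_{k+1}\},
$$
so $g_{t_{k+1}}$ vanishes on this set. Furthermore, by \eqref{dec} and \eqref{Pd},
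$$
y_{k+1}\leqslant\frac{\mathcal E_{t_k}(\rho_k)}{P(\rho_k)}\leqslant3^6\theta\,y_k=\frac{y_k}{4}.
$$
This proves \eqref{ind} for all $k$.

Since $\Sigma$ is smooth, $r(X)\geqslant\lambda\rho_k$ for large $k$. For such $k$, \eqref{ind} gives $f(X)\geqslant t_k\geqslant t_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Exchanging $\varphi$ and $\psi$ in Lemma \ref{Lpoint}, we find that
\begin{equation}\label{two}
c\,\frac{m_\psi(X,\rho)}{m_\varphi(X,\rho)}\leqslant f(X)\leqslant C\,\frac{m_\psi(X,\rho)}{m_\varphi(X,\rho)}
\end{equation}
for every interior ball. Put $\beta:=(2L+1)^{-1}$ and $\rho:=2\beta R$. If $X,X'\in\Sigma_{\beta R}(X_0)$, then $B_\rho(X)$ and $B_\rho(X')$ are interior and $|X-X'|<\rho$. So \eqref{H} follows from \eqref{two} and \eqref{comp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $s\leqslant R$, and suppose that the infimum $a$ and the supremum $b$ of $\psi/\varphi$ over $\Sigma_s(X_0)$ are finite. Apply Theorem \ref{T2} in $B_s(X_0)$ to the positive Jacobi fields $\psi-(a-\delta)\varphi$ and $(b+\delta)\varphi-\psi$, add the two inequalities, and let $\delta\to0$. The result is
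$$
\osc_{\Sigma_{\beta s}(X_0)}\frac\psi\varphi\leqslant\frac{C-1}{C+1}\,\osc_{\Sigma_s(X_0)}\frac\psi\varphi ,
$$
and iteration gives the H\"older estimate. If $U=\R^{n+1}$ and $\psi>0$, then letting $R\to\infty$ in \eqref{H} shows that $\psi/\varphi$ is bounded. Letting $R\to\infty$ in the H\"older estimate then shows that it is constant.
\end{proof}

\section{Proof of Theorem \ref{T3} (the Harnack inequality for differences)}

Let $\Omega:=\{|x|<R/2\}$. The functions $u$ and $v$ are smooth on $\overline\Omega$. Since $\Omega$ is a ball, for each $\tau\in[0,1]$ equation \eqref{MSE} has a unique solution $w_\tau\in C^\infty(\overline\Omega)$ with boundary values $v+\tau(u-v)$; see \cite{GT}. In particular, $w_0=v$ and $w_1=u$.

The linearization of \eqref{MSE} at $w_\tau$ is uniformly elliptic in $\Omega$ and has no zero-order term. By Schauder theory and the implicit function theorem, $\tau\mapsto w_\tau$ is a $C^1$ curve in $C^{2,1/2}(\overline\Omega)$. Its derivative $f_\tau:=\partial_\tau w_\tau$ solves the linearized equation and equals $u-v$ on $\partial\Omega$. Hence $f_\tau>0$ by the maximum principle, and $v\leqslant w_\tau\leqslant u$.

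The graph of $w_\tau$ satisfies $(\Sigma_1)$, $(\Sigma_2)$ in $\Omega\times\R$, and therefore in $B_{R/2}(0)$. The functions
$$
\varphi_\tau:=\frac{1}{\sqrt{1+|\nabla w_\tau|^2}},\qquad \psi_\tau:=f_\tau\,\varphi_\tau
$$
are the normal velocities of two deformations through minimal graphs, namely vertical translation and variation of $\tau$. So both are positive Jacobi fields.

If $x\in S$, then $|w_\tau(x)|<\beta R/4$, and hence $(x,w_\tau(x))\in B_{\beta R/2}(0)$. Theorem \ref{T2} gives
$$
f_\tau(x)\leqslant Cf_\tau(y)\qquad\text{for all }x,y\in S,\ \tau\in[0,1].
$$
Since $\int_0^1f_\tau\,d\tau=u-v$, integration in $\tau$ proves Theorem \ref{T3}. \qed

\begin{proof}[Proof of Corollary \ref{C2}]
After exchanging $u$ and $v$ if necessary and adding a constant to $u$, we may assume that $\inf(u-v)=0$. Fix $x,y\in\R^8$ and $\delta>0$. For large $R$, both points belong to the set $S$ associated with the pair $u+\delta>v$. Therefore
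$$
u(x)-v(x)+\delta\leqslant C\big(u(y)-v(y)+\delta\big).
$$
Taking the infimum over $y$ and letting $\delta\to0$, we get $u(x)=v(x)$. Finally, if two entire graphs are disjoint, then $u-v$ has constant sign, so it is bounded on one side.
\end{proof}

\end{document}
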